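\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathbb B}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\He}{\operatorname{He}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Navier--Stokes equations with Hermite forcing]{Unique ergodicity of the two-dimensional Navier--Stokes equations with degenerate Hermite forcing}
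\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations on the torus, forced in as few as four directions by independent Hermite processes of order $q\ge2$. These processes, the simplest of which is the Rosenblatt process, are non-Gaussian and have long memory. For every viscosity, every order and every self-similarity index, we prove that there is exactly one non-anticipating stationary solution. It attracts all non-anticipating solutions in law and gives the almost sure limit of their time averages. The proof changes the noise only on a bounded time interval, and uses the absolute continuity of stable manifolds in place of Girsanov's theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
This paper concerns the vorticity equation
\begin{equation}\label{eq:NS}
dw=\big(\nu\Delta w-\KK w\cdot\nabla w\big)\,dt+\sum_{j=1}^m e_j\,dZ_j(t)
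\end{equation}
on $\mathbb T^2=(\R/2\pi\Z)^2$. Here $\nu>0$ is the viscosity, $\KK=\nabla^\perp\Delta^{-1}$ is the Biot--Savart operator, and $e_1,\dots,e_m$ are fixed smooth functions, for instance
\begin{equation}\label{eq:four}
\sin x_1,\quad \cos x_1,\quad \sin(x_1+x_2),\quad \cos(x_1+x_2).
\end{equation}
The $Z_j$ are independent \emph{Hermite processes} of order $q\ge2$ and index $H\in(\frac12,1)$. Formally, $\dot Z_j$ is the $q$-th Wick power of a Gaussian noise $\xi_j$ with covariance
\begin{equation}\label{eq:cov}
\E\,\xi_j(t)\xi_j(s)=|t-s|^{-\alpha},\qquad \alpha=\frac{2-2H}{q}.
\end{equation}
The force is thus stationary and non-Gaussian, and its correlations are not integrable. We ask whether the large-time statistics of \eqref{eq:NS} are independent of the initial condition.

For forces that are independent in time, the answer is well known. Unique ergodicity was proved in \cite{KS00,EMS01,BKL01} when sufficiently many modes are forced. Hairer and Mattingly \cite{HM06} proved it for white noise acting only on the modes \eqref{eq:four}, at every viscosity, and bounded degenerate forces were treated in \cite{KNS20}. The common mechanism is to correct the force at all future times, so as to bring two solutions together, and to show that the total probabilistic cost of the corrections is finite.

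Less is known for forces with memory. Hairer \cite{H05} and Hairer and Ohashi \cite{HO07} developed an ergodic theory for finite-dimensional equations driven by fractional Brownian motion. In infinite dimensions, the closest results are those of Kuksin and Shirikyan \cite{KS25} and of Gao and Kuksin \cite{GK26}. They prove exponential mixing for bounded forces whose conditional law given the past is Lipschitz in an exponentially weighted metric on pasts. An extension to algebraic weights of exponent larger than $2$ is announced in \cite{K26}.

Hermite forcing lies outside these theories. It is unbounded, its memory is not summable, and one cannot add a correction to it in the usual way. Indeed, \v Coupek, K\v r\'i\v z and Maslowski \cite{CKM25} showed that equations with additive Rosenblatt noise and different drifts have mutually singular laws on a finite time interval, so that Girsanov's theorem fails. Stationary solutions have been constructed for linear equations with noise of this kind \cite{MT07,C18}. For nonlinear equations, recent work deals with well-posedness \cite{L26} and with the existence of densities \cite{LNN26}. We know of no ergodic theorem for \eqref{eq:NS} with $q\ge2$ at small viscosity, however many modes are forced.

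Our main result, Theorem~\ref{thm:main}, answers the question for all $\nu>0$, $q\ge2$ and $H\in(\frac12,1)$, under the bracket condition that is used for white noise. It gives existence and uniqueness of the stationary solution, convergence in law, and a strong law of large numbers from every initial condition. It does not give a rate of convergence.

The proof makes no corrections at large times. By compactness, the stable manifold of a typical trajectory has finite codimension. We shift the underlying Gaussian noise $\xi$ on a unit time interval, in finitely many directions. Since $\dot Z$ is a local function of $\xi$, this leaves the future force unchanged, while the state sweeps out a finite-dimensional disc that crosses the stable manifolds. Two nearby discs are then matched along these manifolds, in a way that respects sets of positive measure. From the law of $\xi$, this argument needs only that each such shift preserves null sets. The decay of the memory plays no role.

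\begin{remark}
Several ingredients are borrowed. Matching along stable manifolds is Hopf's argument \cite{Hopf39}, in the nonuniform setting of Pesin \cite{P77} and Ruelle \cite{R82}. Absolute continuity of stable foliations for maps of Banach spaces is proved in \cite{LYZ13,BY17}. We need a version for sequences of maps, and prove it through a volume lemma in the manner of Bowen and Ruelle \cite{BR75}. Changing a non-Markovian noise on a finite interval while retaining its future is the idea behind the quasi-Markov property of \cite{HO07}. Hermite-driven equations are differentiated with respect to the underlying Gaussian noise in \cite{LNN26}. Our bracket argument follows \cite{MP06,KNS20}. Dense range and compactness are also combined, without quantitative Malliavin estimates, in \cite{KNS20,LLL26}, where an infinite sequence of corrections is used.
\end{remark}

\subsection{Physical motivation}
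A force acting on a fluid is often a nonlinear function of another fluctuating quantity. For example, a drag force is approximately quadratic in the ambient velocity. If that quantity varies quickly and has short memory, the central limit theorem leads to white noise. If it is Gaussian with correlations of order $t^{-\alpha}$, and the centered function has Hermite rank $q$ with $q\alpha<1$, then the rescaled time integral converges instead to a Hermite process of order $q$ \cite{DM79,T79}. Equation \eqref{eq:NS} is therefore the counterpart, for such inputs, of the white-forced Navier--Stokes equations. The case $q=2$ arises for a generic even function.

\subsection{Paper overview}
Section~\ref{sec:assumptions} states the assumptions and the basic properties of the equation and the noise. Section~\ref{sec:path} places the dynamics on path space and isolates the features that we use. Section~\ref{sec:stationary} contains the main theorems and derives them from two propositions on stable manifolds, which are proved in Section~\ref{sec:proofs}. Section~\ref{sec:existence} constructs an invariant measure. The facts about the Navier--Stokes equations and about Hermite processes are proved in Appendices~\ref{app:NS} and~\ref{app:Hermite}.

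\section{Assumptions and well-posedness}\label{sec:assumptions}

\subsection{Well-posedness}
Let $\HH$ be the space of mean-zero functions in $L^2(\mathbb T^2)$, with norm $|\cdot|$, and let
\[
B(a,b)=\KK a\cdot\nabla b+\KK b\cdot\nabla a .
\]

\begin{assumption}\label{a:brackets}
The functions $e_j\in\HH$ are smooth. The smallest linear space that contains them and is invariant under the maps $B(e_j,\cdot)$, $1\le j\le m$, is dense in $\HH$.
\end{assumption}

This holds for the four functions \eqref{eq:four}; see \cite{HM06,MP06}.

Let $E$ be the space of continuous paths $z\colon[0,1]\to\R^m$ with $z(0)=0$, with the supremum norm. Write $[z]\in[0,\infty]$ for the H\"older seminorm of exponent $\frac12$. Inside the equation, $z(t)$ stands for $\sum_jz_j(t)e_j$. A solution on $[0,1]$ with initial condition $u$ and driving path $z$ is a function $w\in C([0,1];\HH)$ such that
\begin{equation}\label{eq:mild}
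w(t)=e^{\nu t\Delta}u+z(t)+\int_0^te^{\nu(t-s)\Delta}\Big(\nu\Delta z(s)-\tfrac12B(w(s),w(s))\Big)ds .
\end{equation}
Solutions on longer intervals are obtained by concatenation.

\begin{proposition}\label{prop:wp}
For each $(u,z)\in\HH\times E$ there is a unique solution, and $(u,z)\mapsto w$ is smooth with values in $C([0,1];\HH)$. The map $S(u,z)=w(1)$ sends bounded sets to precompact sets, $D_uS(u,z)$ is a compact operator, and $|S(u,0)|\le e^{-\nu}|u|$. Moreover,
\begin{gather}
|S(u,z)|\le e^{-\nu/2}|u|+C(1+[z]^2),\label{eq:energy}\\
\log^+\big(\|D_uS(u,z)\|+\|D_u^2S(u,z)\|\big)\le C(1+|u|+[z]^2)^4 .\label{eq:deriv}
\end{gather}
\end{proposition}

The spreading of the noise to the unforced modes relies on the following property, a variant of observability in \cite{KNS20}.

\begin{definition}
A path $z\in E$ is \emph{irregular} if $c=0$ is the only function $c\in C^1((0,1);\R^m)$ for which $t\mapsto c(t)\cdot z(t)$ is $C^1$ on $(0,1)$.
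\end{definition}

A \emph{dyadic interval of level $N$} is an interval $[i2^{-N},(i+1)2^{-N}]$. For $y\in E$ and $I=[t_0,t_1]$, let $y^{I,j}\in E$ be the path whose $j$-th component is $y_j(t\wedge t_1)-y_j(t\wedge t_0)$ and whose other components vanish.

\begin{proposition}\label{prop:dense}
Suppose that Assumption~\ref{a:brackets} holds and that $z,y\in E$ are irregular. Then for every $u\in\HH$ the vectors $D_zS(u,z)y^{I,j}$, with $I\subset(0,1)$ dyadic and $1\le j\le m$, span a dense subspace of $\HH$.
\end{proposition}

Both propositions are proved in Appendix~\ref{app:NS}.

\subsection{Structure of the noise}
Fix $q\ge2$ and $H\in(\frac12,1)$, so that $0<q\alpha<1$. Let $\beta$ be a two-sided $\R^m$-valued fractional Brownian motion of index $1-\alpha/2$, with independent components, normalized so that $\xi=\dot\beta$ satisfies \eqref{eq:cov}. Let $\xi_N$ be the step function equal to the slope of $\beta$ across each dyadic interval of level $N$, and let $\sigma_N^2$ be the variance of a component of $\xi_N(t)$. Define the Hermite polynomials by $e^{sx-s^2\sigma^2/2}=\sum_k s^k\He_k(x;\sigma^2)/k!$. Componentwise, set
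\begin{equation}\label{eq:Wick}
Z^{(k)}(t)=\lim_{N\to\infty}\int_0^t\He_k\big(\xi_N(s);\sigma_N^2\big)\,ds,\qquad 0\le k\le q,\quad t\in\R .
\end{equation}
The limit exists in $L^2$ and has a continuous version. The force in \eqref{eq:NS} is $Z=Z^{(q)}$. Up to a constant factor, this is the Hermite process of \cite{D79,DM79,T79}.

Put $\omega_n=\beta(n+\cdot)-\beta(n)\in E$, and let $\P$ be the law of $\omega=(\omega_n)_{n\in\Z}$. Let $h_1,h_2,\dots$ enumerate the paths in $E$ whose derivative is the indicator of a dyadic subinterval of $[0,1]$ in one component and zero in the others. Let $\DD$ be their linear span.

\begin{proposition}\label{prop:Hermite}
The measure $\P$ is ergodic under the shift, and adding any $h\in\DD$ to $\omega_0$ preserves its null sets. There are Borel maps $\Psi_k\colon E\to E$ such that $\Psi_k(\omega_n)=Z^{(k)}(n+\cdot)-Z^{(k)}(n)$ almost surely, and $[\Psi_q(\omega_0)]$ has moments of all orders. For $\Law(\omega_0)$-almost every $x$:
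\begin{enumerate}
\item[(a)] for all $h\in\DD$, componentwise,
\begin{equation}\label{eq:shift}
\Psi_q(x+h)(t)=\sum_{k=0}^q\binom qk\int_0^t\dot h^{\,q-k}\,d\Psi_k(x);
\end{equation}
\item[(b)] the paths $\Psi_q(x)$ and $\Psi_{q-1}(x)$ are irregular;
\item[(c)] the set $\Psi_q(x+\DD)$ is dense in $E$.
\end{enumerate}
\end{proposition}

The integrals in \eqref{eq:shift} are finite sums, since $\dot h$ is a step function. The proof is given in Appendix~\ref{app:Hermite}.

\section{Structures on path space}\label{sec:path}

\subsection{The skew flow}
Let $\WW$ be the space of continuous paths $\R\to\R^m$ vanishing at $0$, with the topology of locally uniform convergence. Equation \eqref{eq:NS} defines a jointly continuous semiflow on $\HH\times\WW$,
\[
\Theta_t(u,Z)=\big(w(t),\,Z(t+\cdot)-Z(t)\big),\qquad w(0)=u .
\]
Following \cite{H05,HO07}, we allow the initial condition to depend on the past of the force, but not to carry further information about its future.

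\begin{definition}\label{def:na}
A probability measure on $\HH\times\WW$ is \emph{non-anticipating} if its second marginal is $\Law(Z)$ and the conditional law of $u$ given $Z$ has a version that depends only on $Z|_{(-\infty,0]}$. A \emph{stationary solution} is a non-anticipating measure that is invariant under $\Theta_t$ for all $t\ge0$.
\end{definition}

Deterministic initial conditions are non-anticipating. The maps $\Theta_t$ preserve this class of measures, because $w(t)$ depends only on $u$ and $Z|_{[0,t]}$.

\subsection{Systems driven through an underlying noise}\label{sec:abstract}
It is convenient to work in the following general setting. Let $\HH$ be a separable Hilbert space, and let $X$ and $E$ be separable Banach spaces. Let $\P$ be a probability measure on $\Omega=X^{\Z}$ that is invariant and ergodic under the shift $(\theta\omega)_n=\omega_{n+1}$. Given a Borel map $\Psi\colon X\to E$ and a map $S\colon\HH\times E\to\HH$, consider
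\begin{equation}\label{eq:system}
u_{n+1}=S(u_n,\zeta_n),\qquad \zeta_n=\Psi(\omega_n),
\end{equation}
and the skew product $\Theta(u,\omega)=(S(u,\zeta_0),\theta\omega)$. A measure $\lambda=\P(d\omega)\lambda_\omega(du)$ on $\HH\times\Omega$ is called non-anticipating if $\lambda_\omega$ depends only on $(\omega_n)_{n<0}$. Fix $h_1,h_2,\ldots\in X$, with linear span $\DD$.

\begin{assumption}\label{a:abstract}\leavevmode
\begin{enumerate}
\item[(A1)] Adding any $h\in\DD$ to $\omega_0$ preserves the null sets of $\P$.
\item[(A2)] There are a closed set $\mathcal Z\subset E$ containing $0$ and a Borel set $X_0\subset X$ with $\P(\omega_0\in X_0)=1$ such that, for $x\in X_0$, the map $h\mapsto\Psi(x+h)$ is $C^1$ on finite-dimensional subspaces of $\DD$, and $\Psi(x+\DD)$ is a dense subset of $\mathcal Z$.
\item[(A3)] $S$ is $C^2$ and $D_uS(u,z)$ is always compact. The iterates of $S(\cdot,0)$ tend to $0$ uniformly on compact sets.
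\item[(A4)] For $x\in X_0$ and $u\in\HH$, the vectors $\frac{d}{ds}\big|_{s=0}S(u,\Psi(x+sh_i))$, $i\ge1$, span a dense subspace of $\HH$.
\item[(A5)] Under any non-anticipating measure, the laws of the $u_n$ are tight. Under any invariant one, $\log^+M$ is integrable, where
\[
M(u,\omega)=\sup_{|v-u|\le1}\big(\|D_uS(v,\zeta_0)\|+\|D_u^2S(v,\zeta_0)\|\big).
\]
\end{enumerate}
\end{assumption}

Condition (A1) is imposed on $\omega$. The law of the force $\zeta$ need not admit any shifts.

\begin{lemma}\label{lem:verify}
Under Assumption~\ref{a:brackets}, the objects of Section~\ref{sec:assumptions} satisfy Assumption~\ref{a:abstract}, with $X=\mathcal Z=E$ and $\Psi=\Psi_q$.
\end{lemma}

\begin{proof}
Conditions (A1)--(A3) follow from Propositions~\ref{prop:wp} and~\ref{prop:Hermite}. By \eqref{eq:shift}, the derivatives of $\Psi_q$ at $x$ in the directions $h_i$ are the paths $q\,y^{I,j}$ with $y=\Psi_{q-1}(x)$. Thus (A4) follows from Propositions~\ref{prop:dense} and~\ref{prop:Hermite}(b).

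By \eqref{eq:energy}, $|u_n|\le e^{-\nu n/2}|u_0|+R_n$, where
\[
R_n=C\sum_{k=0}^{n-1}e^{-\nu(n-1-k)/2}(1+[\zeta_k]^2)
\]
is bounded in every $L^p$, uniformly in $n$. So $(u_n,\zeta_n)$ is bounded in probability, and $u_{n+1}=S(u_n,\zeta_n)$ is tight. Under an invariant measure, letting $n\to\infty$ gives $\E(|u_0|\wedge c)^p\le\sup_n\E R_n^p$ for all $c$. Hence $|u_0|$ has all moments, and \eqref{eq:deriv} completes the proof of (A5).
\end{proof}

\section{Stationary solutions and their uniqueness}\label{sec:stationary}

\subsection{Main results}
Let $\mathcal A\subset\HH$ be the closure of the set of points that \eqref{eq:system} can reach from $u_0=0$ in finitely many steps, with arbitrary inputs $\zeta_n\in\mathcal Z$. The first result is proved in Section~\ref{sec:existence}.

\begin{theorem}\label{thm:exist}
Under Assumption~\ref{a:abstract}, there is a non-anticipating $\Theta$-invariant probability measure $\mu_*$ with $\mu_*(\mathcal A\times\Omega)=1$.
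\end{theorem}

By an \emph{observable} we mean a bounded Borel function $G(u,\omega)$ that depends on finitely many coordinates of $\omega$ and is Lipschitz in $u$, uniformly in $\omega$.

\begin{theorem}\label{thm:abstract}
Suppose that Assumption~\ref{a:abstract} holds. For every non-anticipating $\lambda$ and every observable $G$,
\[
\int G\circ\Theta^n\,d\lambda\to\int G\,d\mu_*,\qquad\text{and}\qquad
\frac1n\sum_{k=0}^{n-1}G\circ\Theta^k\to\int G\,d\mu_*\quad\lambda\text{-a.s.}
\]
\end{theorem}

Our main result is the following consequence.

\begin{theorem}\label{thm:main}
Let $\nu>0$, $q\ge2$ and $H\in(\frac12,1)$, and suppose that Assumption~\ref{a:brackets} holds. Then \eqref{eq:NS} has exactly one stationary solution $\mu$. For every non-anticipating initial law $\lambda$, and in particular for every deterministic $w(0)\in\HH$:
\begin{enumerate}
\item[(i)] $(\Theta_t)_*\lambda\to\mu$ weakly as $t\to\infty$;
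\item[(ii)] almost surely, for all bounded continuous $f\colon\HH\to\R$,
\[
\lim_{T\to\infty}\frac1T\int_0^Tf(w(t))\,dt=\int f(u)\,\mu(du,dZ).
\]
\end{enumerate}
\end{theorem}

\subsection{Two propositions on stable manifolds}
Fix $\kappa>0$ and a sequence of $C^1$ maps $f_k\colon\HH\to\HH$, $k\ge0$, and write $f^n=f_{n-1}\circ\dots\circ f_0$. Given $x\in\HH$ and a linear map $\Gamma\colon\R^d\to\HH$, set
\[
x_k=f^k(x),\qquad L_k=e^\kappa Df_k(x_k),\qquad L_{k,j}=L_{k-1}\cdots L_j,\qquad T_k=L_{k,0}\Gamma ,
\]
with $L_{j,j}$ the identity. We allow $d=0$, in which case $\R^d$ is a point of Lebesgue measure one.

\begin{definition}\label{def:regular}
For $K\ge1$, the pair $(x,\Gamma)$ is \emph{$K$-regular} if there are linear maps $\Pi_k\colon\HH\to\R^d$ with $\Pi_0\Gamma=\mathrm{Id}$ and $\Pi_{k+1}L_k=\Pi_k$ such that, for all $j\ge0$,
\begin{gather}
\max\Big\{\|\Pi_j\|,\ \max_{k\le j}\|T_k\Pi_j\|,\ \sup_{k\ge j}\|L_{k,j}-T_k\Pi_j\|\Big\}\le Ke^{\kappa j/4},\label{eq:R1}\\
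\|Df_j(y)-Df_j(x_j)\|\le Ke^{\kappa j/4}|y-x_j|\qquad\text{if }|y-x_j|\le1 .\label{eq:R2}
\end{gather}
It is \emph{regular} if it is $K$-regular for some $K$.
\end{definition}

The first proposition says that regular pairs are typical.

\begin{proposition}\label{prop:regular}
Suppose that Assumption~\ref{a:abstract} holds. There are $\kappa>0$, a Borel set $\mathcal G$ with $\mu_*(\mathcal G)=1$, and a measurable family of closed subspaces $V(u,\omega)\subset\HH$ of finite codimension with the following property. If $(u,\omega)\in\mathcal G$ and $\Gamma$ is injective with range complementary to $V(u,\omega)$, then $(u,\Gamma)$ is regular for the maps $f_k=S(\cdot,\zeta_k)$.
\end{proposition}

The second is deterministic. Let $\BB$ be the closed ball of radius $2$ in $\R^d$.

\begin{proposition}\label{prop:match}
Let $\gamma\colon\R^d\to\HH$ be $C^1$. Suppose that the set of $a$ with $|a|\le1$ for which $(\gamma(a),D\gamma(a))$ is regular is not a null set. Then there is $\delta>0$ with the following property. If $\gamma_1,\gamma_2\colon\R^d\to\HH$ are $C^1$ with $\|\gamma_s-\gamma\|_{C^1(\BB)}<\delta$, and $A_1,A_2\subset\BB$ are Borel sets with $\Leb(\BB\setminus A_s)<\delta$, then there are $b_1\in A_1$ and $b_2\in A_2$ such that
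\[
\big|f^n(\gamma_1(b_1))-f^n(\gamma_2(b_2))\big|\le e^{-\kappa n}\qquad\text{for all }n\ge0 .
\]
\end{proposition}

\subsection{Proofs of the main results}
Write $(u,\omega)\sim(u',\omega')$ if $\omega_n=\omega_n'$ for all but finitely many $n$ and the corresponding trajectories of \eqref{eq:system} satisfy $|u_n-u_n'|\to0$. The two propositions yield a zero-one law.

\begin{lemma}\label{lem:01}
Suppose that Assumption~\ref{a:abstract} holds. Let $\lambda$ be non-anticipating, and let $\Phi\colon\HH\times\Omega\to\R$ be a Borel function that is constant on the classes of $\sim$. Then $\Phi$ agrees $\lambda$-almost everywhere with a function of $\omega$ alone.
\end{lemma}

\begin{proof}
By considering level sets, we may assume that $\Phi$ is an indicator. Let $\widehat\lambda=\P(d\omega)\lambda_\omega(du^1)\lambda_\omega(du^2)$, and suppose for a contradiction that
\[
p=\widehat\lambda\big(\Phi(u^1,\omega)\ne\Phi(u^2,\omega)\big)>0 .
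\]
By (A5), there is a compact set $\mathcal C\subset\HH$ with $\lambda(u_n\notin\mathcal C)<p/8$ for all $n\ge0$.

\emph{Step 1: late modifications do not change $\Phi$.} Let $g\in\DD^{\Z}$ have finitely many nonzero entries. We claim that
\begin{equation}\label{eq:late}
\lambda\big(\Phi(u,\omega+\theta^{-N}g)\ne\Phi(u,\omega)\big)\to0\qquad\text{as }N\to\infty .
\end{equation}
By (A1) and stationarity, the law of $\omega+g$ has a density $R$ with respect to $\P$. For large $N$, adding $\theta^{-N}g$ does not affect the negative coordinates, and so does not affect $\lambda_\omega$. The image of $\lambda$ under this modification therefore has density $R\circ\theta^N$ with respect to $\lambda$. These densities have a common distribution, so they are uniformly integrable. Now approximate $\Phi$ in $L^1(\lambda)$ by an indicator that depends on $u$ and finitely many coordinates of $\omega$. For large $N$ the modification leaves this indicator unchanged, and \eqref{eq:late} follows.

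\emph{Step 2: a reference disc.} For a finite list of indices $\mathbf i=(i_1,\dots,i_d)$ and $a\in\R^d$, put $h_{\mathbf i}(a)=\sum_ra_rh_{i_r}$. We also regard $h_{\mathbf i}(a)$ as an element of $\DD^{\Z}$ supported at the coordinate $0$. Define
\[
\gamma_y(a)=\gamma^{\omega,\mathbf i}_y(a)=S\big(y,\Psi(\omega_0+h_{\mathbf i}(a))\big),\qquad f_k=S(\cdot,\zeta_{k+1}).
\]
The maps $f_k$ do not depend on $\omega_0$. We claim that for almost every $\omega$ there are $y\in\mathcal A$ and $\mathbf i$ such that $\gamma_y$ satisfies the hypothesis of Proposition~\ref{prop:match}.

Let $F_{\mathbf i}$ be the measurable set of pairs $(y,\omega)$ such that $\omega_0\in X_0$, $\Theta(y,\omega)\in\mathcal G$, and $D\gamma_y(0)$ is injective with range complementary to $V(\Theta(y,\omega))$. A dense subspace projects onto every quotient by a closed subspace of finite codimension. Hence, by (A4), the sets $F_{\mathbf i}$ cover $\mu_*$-almost every point.

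Write $\tau_a(y,\omega)=(y,\omega+h_{\mathbf i}(a))$. Let $N_{\mathbf i}$ be the set of points $(y,\omega)\in F_{\mathbf i}$ for which $\{|a|\le1:\tau_a(y,\omega)\in F_{\mathbf i}\}$ is null. Covering $\R^d$ by countably many balls of diameter one, we see that $\{a:\tau_a(y,\omega)\in N_{\mathbf i}\}$ is null for every $(y,\omega)$. By Fubini's theorem, $\mu_*(\tau_a^{-1}N_{\mathbf i})=0$ for some $a$. Since $\mu_*$ is non-anticipating, $\tau_a$ preserves its null sets, so $\mu_*(N_{\mathbf i})=0$. Finally, if $\tau_a(y,\omega)\in F_{\mathbf i}$, then $(\gamma_y(a),D\gamma_y(a))$ is regular by Proposition~\ref{prop:regular}. As $\mu_*(\mathcal A\times\Omega)=1$, the claim follows.

\emph{Step 3: steering to the disc.} Fix $\omega$ as in Step 2, with all its coordinates in $X_0$, and take $y$ and $\mathbf i$ from that step. Take a rational $\delta>0$ from Proposition~\ref{prop:match}. The map $y'\mapsto\gamma_{y'}$ is continuous into $C^1(\BB)$, so $y$ has an open neighborhood $\mathcal U$ on which $\|\gamma_{y'}-\gamma_y\|_{C^1(\BB)}<\delta$.

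Since $y\in\mathcal A$, some inputs $z_1,\dots,z_r\in\mathcal Z$ take $0$, and hence a neighborhood of $0$, into $\mathcal U$. By (A3), there is $\ell(\omega)$ such that for each $\ell\ge\ell(\omega)$ the input sequence $(0,\dots,0,z_1,\dots,z_r)$ of length $\ell$ takes all of $\mathcal C$ into $\mathcal U$. By compactness, so does every sufficiently close sequence. By (A2), one such sequence has the form $(\Psi(\omega_n+g_n))_{-\ell\le n<0}$, where each $g_n$ is a rational combination of the $h_i$. Set $g_n=0$ for the other $n$. Proposition~\ref{prop:match} now gives the following property of $(\omega,\ell,\mathbf i,\delta,g)$.
\begin{quote}
$(*)$ For all $v^1,v^2\in\mathcal C$ and all Borel sets $A_1,A_2\subset\BB$ with $\Leb(\BB\setminus A_s)<\delta$, there are $b_s\in A_s$ such that the distance between the trajectories started from $v^s$ at time $-\ell$ with noises $\omega+g+h_{\mathbf i}(b_s)$, $s=1,2$, tends to zero.
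\end{quote}
There are only countably many triples $(\mathbf i,\delta,g)$, and outer measure is continuous along increasing sequences of sets. We can therefore fix first $\ell$, and then a finite set $\mathcal F$ of triples with $g$ supported in $\{-\ell,\dots,-1\}$, such that
\[
\Omega'=\{\omega:(*)\text{ holds for some triple in }\mathcal F\}
\]
has outer measure greater than $1-p/4$.

\emph{Step 4: conclusion.} For $N>\ell$, consider the event that $\Phi(u^1,\omega)\ne\Phi(u^2,\omega)$, that $u^1_{N-\ell},u^2_{N-\ell}\in\mathcal C$, and that for $s=1,2$ and every triple in $\mathcal F$ the set
\[
A_s=\big\{b\in\BB:\Phi\big(u^s,\omega+\theta^{-N}(g+h_{\mathbf i}(b))\big)=\Phi(u^s,\omega)\big\}
\]
satisfies $\Leb(\BB\setminus A_s)<\delta$. By \eqref{eq:late} and dominated convergence in $b$, the last requirement holds with probability tending to one. So for large $N$ the event has $\widehat\lambda$-probability greater than $p/2$.

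The set of $\omega$ for which the event has positive conditional probability is measurable and has measure greater than $p/2$. It therefore meets $\theta^{-N}\Omega'$. Pick $(u^1,u^2,\omega)$ in the event with $\theta^N\omega\in\Omega'$, and apply $(*)$ with $v^s=u^s_{N-\ell}$. We obtain finite modifications $\omega^1,\omega^2$ of $\omega$ such that $(u^1,\omega^1)\sim(u^2,\omega^2)$ and $\Phi(u^s,\omega^s)=\Phi(u^s,\omega)$. This contradicts $\Phi(u^1,\omega)\ne\Phi(u^2,\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Let $G_n=G\circ\Theta^n$ and $\lambda'=(\lambda+\mu_*)/2$, which is non-anticipating. If $(u,\omega)\sim(u',\omega')$, then $G_n(u,\omega)-G_n(u',\omega')\to0$.

Suppose that $\int G_{n_j}d\lambda\to c$ along some sequence $n_j\to\infty$. By weak compactness in $L^2(\lambda')$ and Mazur's lemma, there are convex combinations $Y_i$ of $\{G_{n_j}:j\ge i\}$ that converge $\lambda'$-almost everywhere. The function $\Phi=\limsup_iY_i$ is constant on the classes of $\sim$, so by Lemma~\ref{lem:01} it is $\lambda'$-almost everywhere a function of $\omega$. Since $\lambda$ and $\mu_*$ have the same second marginal,
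\[
c=\int\Phi\,d\lambda=\int\Phi\,d\mu_*=\int G\,d\mu_* .
\]
This proves the first assertion.

Next let $\Phi=\limsup_n\frac1n\sum_{k<n}G_k$. Again $\Phi=\Phi_0(\omega)$ holds $\lambda'$-almost everywhere. Since $\Phi\circ\Theta=\Phi$ and $\mu_*$ is invariant, $\Phi_0\circ\theta=\Phi_0$ almost surely. So $\Phi_0$ is constant, and Birkhoff's theorem for $\mu_*$ identifies the constant as $\int G\,d\mu_*$. Applying the same argument to $-G$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:verify}, Theorems~\ref{thm:exist} and~\ref{thm:abstract} apply. Identify $\WW$ with $E^{\Z}$ through the increments over unit intervals, so that $Z$ corresponds to $(\zeta_n)_{n\in\Z}$. Let $\mu$ be the law of $(u,Z)$ under $\mu_*$. The past of $Z$ is a function of $(\omega_n)_{n<0}$, so each non-anticipating $\lambda$ on $\HH\times\WW$ lifts to a non-anticipating measure on $\HH\times\Omega$. Bounded Lipschitz functions of $(u,\zeta_{-k},\dots,\zeta_k)$ are observables. Hence
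\begin{equation}\label{eq:integer}
(\Theta_n)_*\lambda\to\mu\quad\text{weakly as }n\to\infty\text{ through the integers.}
\end{equation}
By Lemma~\ref{lem:closed} below, $\mu$ is non-anticipating. For $t\ge0$, the measure $(\Theta_t)_*\mu$ is non-anticipating and $\Theta_1$-invariant, so it equals $\mu$ by \eqref{eq:integer}. Thus $\mu$ is a stationary solution, and by \eqref{eq:integer} it is the only one.

If $t_j=n_j+s_j$ with integers $n_j\to\infty$ and $s_j\to s$ in $[0,1]$, then joint continuity gives $(\Theta_{t_j})_*\lambda\to(\Theta_s)_*\mu=\mu$. This proves (i).

For (ii), apply Theorem~\ref{thm:abstract} to a countable convergence-determining family of bounded Lipschitz functions on $\HH\times E$. Almost surely, the empirical measures of $(w(n),\zeta_n)$ converge weakly to the law of $(u,\zeta_0)$ under $\mu$. The integral $\int_0^1f(w(t))\,dt$ is a bounded continuous function of $(w(0),\zeta_0)$, and by stationarity its mean under $\mu$ is $\int f\,d\mu$. This gives (ii).
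\end{proof}

\section{Proofs of Propositions~\ref{prop:regular} and~\ref{prop:match}}\label{sec:proofs}

We use Ruelle's multiplicative ergodic theorem \cite[Section~2]{R82} in the following form. Let $\Theta$ preserve a probability measure, and let $A$ be a measurable map into the compact operators on $\HH$ with $\log^+\|A\|$ integrable. Write $A^n(\mathsf x)=A(\Theta^{n-1}\mathsf x)\cdots A(\mathsf x)$. For almost every $\mathsf x$, the exponent $\lim_n\frac1n\log|A^n(\mathsf x)v|\in[-\infty,\infty)$ exists for all $v\in\HH$. Its finite values can accumulate only at $-\infty$. For $c\in\R$, the vectors with exponent less than $c$ form a closed subspace of finite codimension. These values and subspaces depend measurably on $\mathsf x$, and the values and codimensions are $\Theta$-invariant. In finite dimensions, the exponents are also the growth rates of the singular values of $A^n(\mathsf x)$.

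Call a finite measurable function $C\ge1$ \emph{tempered} if $\frac1n\log C\circ\Theta^n\to0$ almost everywhere. This holds as soon as the positive or the negative part of $\log C\circ\Theta-\log C$ is integrable. Indeed, the limit then exists in $[-\infty,\infty]$ by Birkhoff's theorem, and the sequence tends to zero in probability by invariance.

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Apply Ruelle's theorem to $A(\mathsf x)=D_uS(u,\zeta_0)$, where $\mathsf x=(u,\omega)$, under $\mu_*$. The law of each exponent has at most countably many atoms. So we can choose $\kappa>0$ such that $-\kappa$ is almost surely not an exponent. Let $L=e^\kappa A$, and let $V(\mathsf x)$ be the space of vectors whose exponent for $L$ is negative. All other vectors have a positive exponent. Since $L(\mathsf x)^{-1}V(\Theta\mathsf x)=V(\mathsf x)$ and the codimensions agree, $L(\mathsf x)$ induces a bijection
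\[
\bar L(\mathsf x)\colon\HH/V(\mathsf x)\to\HH/V(\Theta\mathsf x).
\]

By (A5), $1\vee M$ is tempered. This gives \eqref{eq:R2}, and shows that $1\vee\|L\|$ is tempered. By the uniform boundedness principle,
\[
C_1(\mathsf x)=1\vee\sup_{n\ge0}\big\|L^n(\mathsf x)|_{V(\mathsf x)}\big\|
\]
is finite. It is tempered because $C_1\le(1\vee\|L\|)\,C_1\circ\Theta$.

Use a subscript $k$ for evaluation at $\Theta^k\mathsf x$. Let $\pi_k\colon\HH\to\HH/V_k$ be the quotient map, and let $\iota_k$ be its isometric right inverse with range $V_k^\perp$. Then
\begin{equation}\label{eq:triangular}
L_k\iota_k=\iota_{k+1}\bar L_k+Q_k,
\end{equation}
where $Q_k$ takes values in $V_{k+1}$ and $\|Q_k\|\le\|L_k\|$. Iterating,
\begin{equation}\label{eq:iterated}
L_{k,0}\iota_0=\iota_k\bar L_{k,0}+\sum_{j<k}L_{k,j+1}Q_j\bar L_{j,0}.
\end{equation}
Suppose that a class $\bar v\ne0$ had a nonpositive exponent for the finite-dimensional cocycle $\bar L$. By \eqref{eq:iterated} and temperedness, $\iota_0\bar v\notin V_0$ would have a nonpositive exponent for $L$, which is impossible. So all exponents of $\bar L$ are positive, and
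\[
C_2(\mathsf x)=1\vee\sup_{n\ge0}\big\|\bar L^n(\mathsf x)^{-1}\big\|
\]
is finite. It is tempered because $C_2\circ\Theta\le(1\vee\|L\|)\,C_2$. Let $\mathcal G$ be a Borel set of full measure on which all these facts hold along the forward orbit.

Now let $\mathsf x\in\mathcal G$ and let $\Gamma$ be as in the statement. Then $\pi_kT_k=\bar L_{k,0}\pi_0\Gamma$ is invertible. Set
\[
\Pi_k=(\pi_kT_k)^{-1}\pi_k,\qquad \sigma_k=T_k(\pi_kT_k)^{-1}.
\]
Clearly $\Pi_0\Gamma=\mathrm{Id}$ and $\Pi_{k+1}L_k=\Pi_k$. The map $\sigma_0-\iota_0$ takes values in $V_0$, and $\sigma_k=L_{k,0}\sigma_0\bar L_{k,0}^{-1}$. By \eqref{eq:iterated},
\[
\sigma_k=\iota_k+L_{k,0}(\sigma_0-\iota_0)\bar L_{k,0}^{-1}+\sum_{j<k}L_{k,j+1}Q_j\bar L_{k,j}^{-1}.
\]
The $j$-th summand has norm at most $C_1(\Theta^{j+1}\mathsf x)\|L_j\|C_2(\Theta^j\mathsf x)$. Hence $\|\sigma_k\|$ grows subexponentially. Finally, $\mathrm{Id}-\sigma_j\pi_j$ takes values in $V_j$, and
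\begin{align*}
\|\Pi_j\|&\le\|(\pi_0\Gamma)^{-1}\|\,C_2(\mathsf x),\\
\|T_k\Pi_j\|&=\|\sigma_k\bar L_{j,k}^{-1}\pi_j\|\le\|\sigma_k\|\,C_2(\Theta^k\mathsf x)&&(k\le j),\\
\|L_{k,j}-T_k\Pi_j\|&=\|L_{k,j}(\mathrm{Id}-\sigma_j\pi_j)\|\le C_1(\Theta^j\mathsf x)(1+\|\sigma_j\|)&&(k\ge j).
\end{align*}
This gives \eqref{eq:R1} for a sufficiently large $K$.
\end{proof}

For Proposition~\ref{prop:match}, introduce the metrics
\[
\varrho_n(y,y')=\max_{0\le k\le n}e^{\kappa k}|f^k(y)-f^k(y')| .
\]
Given $(x,\Gamma)$, define a norm on $\R^d$, and the volume of its unit ball, by
\[
|p|_n=\max\{|p|,|T_0p|,\dots,|T_np|\},\qquad v_n=\Leb\{p:|p|_n\le1\}.
\]
The next lemma shows that a $\varrho_n$-ball cuts comparable volumes out of all nearby discs, uniformly in $n$.

\begin{lemma}\label{lem:volume}
There is $\rho_0=\rho_0(K,\kappa)\in(0,1]$ with the following property. Let $(x,\Gamma)$ be $K$-regular and $0<\rho\le\rho_0$. Let $\gamma\colon\R^d\to\HH$ be $C^1$, with $|\gamma(0)-x|\le\rho/(4K)$ and $\|D\gamma(b)-\Gamma\|\le1/(4K)$ for $|b|\le\rho$. Then for every $n\ge0$ the set
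\[
O_n=\{b:|b|\le\rho,\ \varrho_n(\gamma(b),x)\le\rho\}
\]
satisfies $12^{-d}\rho^dv_n\le\Leb(O_n)\le6^d\rho^dv_n$.
\end{lemma}

\begin{proof}
Set $y_{-1}=b$ and $y_k=e^{\kappa k}(f^k(\gamma(b))-x_k)$ for $k\ge0$. Then $y_0=\Gamma b+R_0(b)$ and $y_{k+1}=L_ky_k+R_{k+1}(y_k)$, where
\[
R_0(b)=\gamma(b)-x-\Gamma b,\qquad R_{k+1}(y)=e^{\kappa(k+1)}\big(f_k(x_k+e^{-\kappa k}y)-x_{k+1}\big)-L_ky .
\]
We have $R_{k+1}(0)=0$, and \eqref{eq:R2} gives $\|DR_{k+1}(y)\|\le Ke^{\kappa}e^{-3\kappa k/4}|y|$ for $|y|\le1$. Put
\[
\varepsilon_j=Ke^{\kappa j/4}\sup_{|y|\le\rho}\|DR_j(y)\| .
\]
Then $\varepsilon_0\le\frac14$, and we choose $\rho_0$ so that $\sum_{j\ge1}\varepsilon_j\le\frac14$.

With the convention $T_{-1}=\mathrm{Id}$, variation of constants gives
\begin{equation}\label{eq:voc}
y_k=T_kb+\sum_{j=0}^kL_{k,j}R_j(y_{j-1}),\qquad p_n(b):=\Pi_ny_n=b+\sum_{j=0}^n\Pi_jR_j(y_{j-1}).
\end{equation}
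Eliminating $b$ from the first term, we find that with $p=p_n(b)$,
\begin{equation}\label{eq:LP}
y_k=T_kp+\sum_{j=0}^nG_{k,j}R_j(y_{j-1}),\qquad -1\le k\le n .
\end{equation}
Here $G_{k,j}=L_{k,j}-T_k\Pi_j$ for $j\le k$, and $G_{k,j}=-T_k\Pi_j$ for $j>k$. Conversely, suppose that $\mathbf y=(y_{-1},\dots,y_n)$ solves \eqref{eq:LP} for some $p$. Substituting the equation for $k=-1$ into the others recovers \eqref{eq:voc}. So $\mathbf y$ is the orbit of $b=y_{-1}$, and $p=p_n(b)$.

Give $\R^d\times\HH^{n+1}$ the maximum norm, and write \eqref{eq:LP} as $\mathbf y=\mathcal Tp+\mathcal N(\mathbf y)$. Then $\|\mathcal Tp\|=|p|_n$, and $b\in O_n$ exactly when $\|\mathbf y\|\le\rho$. By \eqref{eq:R1}, $\|\mathcal N(0)\|\le\rho/4$, and $\|D\mathcal N\|\le\sum_j\varepsilon_j\le\frac12$ on the ball of radius $\rho$. It follows that $p_n$ is injective on $O_n$, and that $|p_n(b)|_n\le2\rho$ there. If $|p|_n\le\rho/4$, the contraction principle gives a solution in that ball. Thus
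\begin{equation}\label{eq:image}
\{|p|_n\le\rho/4\}\subset p_n(O_n)\subset\{|p|_n\le2\rho\}.
\end{equation}

It remains to bound the Jacobian of $p_n$ at $b\in O_n$. For $0\le k<n$, differentiate \eqref{eq:LP} in $b$, with $k$ in place of $n$. Since $\|D\mathcal N\|\le\frac12$, we get $Dy_k=M_kDp_k$ for a linear map $M_k$ with $|M_kp|\le2|p|_k$. By \eqref{eq:voc},
\[
Dp_0=\mathrm{Id}+\Pi_0DR_0,\qquad Dp_{k+1}=\big(\mathrm{Id}+\Pi_{k+1}DR_{k+1}M_k\big)Dp_k .
\]
We have $\|\Pi_0DR_0\|\le\frac14$. By \eqref{eq:R1}, the operator $\Pi_{k+1}DR_{k+1}M_k$ has norm at most $2\varepsilon_{k+1}$ on $(\R^d,|\cdot|_k)$, so its eigenvalues have modulus at most $2\varepsilon_{k+1}$. Therefore
\[
3^{-d}\le\Big(\tfrac34\prod_{j\ge1}(1-2\varepsilon_j)\Big)^d\le|\det Dp_n|\le\Big(\tfrac54\prod_{j\ge1}(1+2\varepsilon_j)\Big)^d\le3^d .
\]
The change of variables formula and \eqref{eq:image} complete the proof.
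\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
For some $K$, the set $\Lambda$ of $a$ with $|a|\le1$ for which $(\gamma(a),D\gamma(a))$ is $K$-regular has outer measure $c>0$. Choose $\rho\le\rho_0/2$ such that $\|D\gamma(a)-D\gamma(b)\|\le1/(8K)$ whenever $a,b\in\BB$ and $|a-b|\le2\rho$. Set
\[
\delta=\min\Big\{\frac{\rho}{8K},\ \frac{c}{2\cdot144^{d}}\Big\}.
\]
Let $\gamma_s$ and $A_s$ be as in the statement. By inner regularity, we may assume that the $A_s$ are compact.

Fix $n$. Choose a maximal family $a_1,\dots,a_r\in\Lambda$ whose pairwise distances exceed $2\rho$ in the metric $\max\{|a-a'|,\varrho_n(\gamma(a),\gamma(a'))\}$. It is finite because $\BB$ is compact in this metric. Let $v_{n,i}$ be the volume $v_n$ associated with $(\gamma(a_i),D\gamma(a_i))$. The closed balls of radius $2\rho$ about the $a_i$ cover $\Lambda$. Lemma~\ref{lem:volume}, applied to $\gamma(a_i+\cdot)$ with radius $2\rho$, gives
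\[
c\le12^d\rho^d\sum_iv_{n,i}.
\]
For fixed $s$, the sets
\[
O_i^s=\{b:|b-a_i|\le\rho,\ \varrho_n(\gamma_s(b),\gamma(a_i))\le\rho\}\subset\BB,\qquad 1\le i\le r,
\]
are disjoint by the triangle inequality. Lemma~\ref{lem:volume}, applied to $\gamma_s(a_i+\cdot)$ with radius $\rho$, gives $\Leb(O_i^s)\ge12^{-d}\rho^dv_{n,i}$. If for each $i$ one of $O_i^1\cap A_1$ and $O_i^2\cap A_2$ were empty, we would have
\[
2\delta>\Leb(\BB\setminus A_1)+\Leb(\BB\setminus A_2)\ge12^{-d}\rho^d\sum_iv_{n,i}\ge144^{-d}c,
\]
contrary to the choice of $\delta$. So both are nonempty for some $i$, and the compact set
\[
\{(b_1,b_2)\in A_1\times A_2:\varrho_n(\gamma_1(b_1),\gamma_2(b_2))\le2\rho\}
\]
is nonempty. These sets decrease with $n$. Since $2\rho\le1$, any point of their intersection has the required property.
\end{proof}

\section{Existence of an invariant measure}\label{sec:existence}

The map $\Psi$ is only measurable, so $\Theta$ need not be continuous. The following standard fact (see \cite{Cr02}) allows the Krylov--Bogoliubov argument to go through.

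\begin{lemma}\label{lem:closed}
Let $Y$ and $Y'$ be Polish spaces, and let $\Xi\colon Y\to Y'$ be Borel. Suppose that probability measures $\lambda_n$ on $\HH\times Y$ have a common second marginal and converge weakly to $\lambda$. Then for every bounded continuous $F$,
\[
\int F(u,y,\Xi(y))\,d\lambda_n\to\int F(u,y,\Xi(y))\,d\lambda .
\]
In particular, weak limits of non-anticipating measures, on $\HH\times\Omega$ or on $\HH\times\WW$, are non-anticipating.
\end{lemma}

\begin{proof}
By Lusin's theorem, $\Xi$ is continuous on a closed set $Y_\varepsilon$ of marginal measure at least $1-\varepsilon$. By Tietze's theorem, the integrand agrees on $\HH\times Y_\varepsilon$ with a continuous function bounded by $\sup|F|$. Letting $n\to\infty$ and then $\varepsilon\to0$ proves the convergence.

A measure with the correct second marginal is non-anticipating exactly when
\[
\int f(u)\big(g-\E[g\,|\,\text{past}]\big)\,d\lambda=0
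\]
for all bounded continuous $f$ and all bounded Borel functions $g$ of the noise. By the first part, this identity passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $\lambda_n=\frac1n\sum_{k<n}\Theta^k_*(\delta_0\otimes\P)$. These measures are non-anticipating. They are carried by the closed set $\mathcal A\times\Omega$ by (A2), and they are tight by (A5). Let $\mu_*$ be a weak limit point. It is carried by $\mathcal A\times\Omega$, and it is non-anticipating by Lemma~\ref{lem:closed}. For bounded continuous $F$ on $\HH\times\Omega$ we have $\int(F\circ\Theta-F)\,d\lambda_n=O(1/n)$. Lemma~\ref{lem:closed}, with $\Xi(\omega)=\Psi(\omega_0)$, gives $\int F\circ\Theta\,d\mu_*=\int F\,d\mu_*$.
\end{proof}

\appendix

\section{The Navier--Stokes equations with a continuous driving path}\label{app:NS}

We have $B(a,b)=\operatorname{div}(b\,\KK a+a\,\KK b)$. The embeddings $H^1\subset L^4$ and $L^{4/3}\subset H^{-1/2}$ give $\|B(a,b)\|_{H^{-3/2}}\le C|a||b|$. Hence
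\begin{equation}\label{eq:smoothing}
\|e^{\nu t\Delta}B(a,b)\|_{H^\sigma}\le Ct^{-3/4-\sigma/2}|a||b|,\qquad 0<t\le1,\quad 0\le\sigma\le\tfrac14 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:wp}]
Local existence and uniqueness for \eqref{eq:mild} follow from \eqref{eq:smoothing} and the contraction principle. The path $z$ is continuous in time and smooth in space. By the usual parabolic bootstrap, $w-z$ is $C^1$ for $t>0$ with values in every Sobolev space.

Let $\bar z\in E$ be piecewise linear, $r=z-\bar z$ and $v=w-r$. Then
\[
\partial_tv=\nu\Delta(v+r)-\KK w\cdot\nabla v-\KK(v+r)\cdot\nabla r+\dot{\bar z}.
\]
Since $\KK w$ is divergence free, taking the inner product with $v$ gives
\begin{equation}\label{eq:v}
\frac{d}{dt}|v|\le(-\nu+C_0\|r\|_\infty)|v|+C\big(\|r\|_\infty+\|r\|_\infty^2+\|\dot{\bar z}\|_\infty\big).
\end{equation}
The choice $\bar z=0$ shows that the solution exists on $[0,1]$ and is bounded for $(u,z)$ in bounded sets. It also gives $|S(u,0)|\le e^{-\nu}|u|$.

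If $[z]<\infty$, let $\bar z$ interpolate $z$ at the points $k/n$. Then $r(0)=r(1)=0$, $\|r\|_\infty\le2[z]n^{-1/2}$ and $\|\dot{\bar z}\|_\infty\le[z]n^{1/2}$. We can choose $n\le C(1+[z]^2)$ with $C_0\|r\|_\infty\le\nu/2$. Then \eqref{eq:v} gives \eqref{eq:energy}, together with
\[
R:=\sup_{t\le1}|w(t)|\le|u|+C(1+[z]^2).
\]

Equation \eqref{eq:mild} is polynomial in $(w,u,z)$. Its linearization in $w$ is $\mathrm{Id}+\mathcal V$, where
\[
\mathcal V\eta(t)=\int_0^te^{\nu(t-s)\Delta}B(w(s),\eta(s))\,ds .
\]
By \eqref{eq:smoothing}, $\mathcal V$ has norm at most $CR\chi^{-1/4}$ for the norm $\sup_te^{-\chi t}|\eta(t)|$. Taking $\chi=C'(1+R)^4$ shows that $\|(\mathrm{Id}+\mathcal V)^{-1}\|\le2e^\chi$ on $C([0,1];\HH)$. The implicit function theorem gives smoothness, with $\|D_uS\|\le2e^\chi$ and $\|D_u^2S\|\le Ce^{3\chi}$. This proves \eqref{eq:deriv}. Finally, \eqref{eq:smoothing} with $\sigma=\frac14$ shows that $S$ and $D_uS(u,z)$ map bounded sets to bounded subsets of $H^{1/4}$, which gives the compactness statements.
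\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $\varphi_1\in\HH$ be orthogonal to all the vectors in the statement. Put $\mathcal L(t)=\nu\Delta-B(w(t),\cdot)$, and let $\varphi$ solve the backward parabolic equation
\[
\partial_t\varphi=-\mathcal L(t)^*\varphi\quad\text{on }(0,1),\qquad\varphi(1)=\varphi_1 .
\]
Both $\varphi$ and $v=w-z$ are $C^1$ on $(0,1)$ with values in every Sobolev space. Set $a_j(t)=\langle\varphi(t),e_j\rangle$.

Fix a dyadic interval $I=[t_0,t_1]\subset(0,1)$ and an index $j$. Let $\eta$ be the derivative of $w$ in the direction $y^{I,j}$, and let $Y(t)$ be the nonzero component of $y^{I,j}$. Then $\eta=0$ on $[0,t_0]$, and $\partial_t(\eta-Ye_j)=\mathcal L\eta$. Hence
\[
\frac d{dt}\langle\varphi,\eta-Ye_j\rangle=Y\langle\varphi,\mathcal Le_j\rangle=-Ya_j' .
\]
After time $t_1$ the function $Y$ is constant, and so is $\langle\varphi,\eta\rangle$. Integrating over $I$, we obtain
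\[
0=\langle\varphi_1,\eta(1)\rangle=a_j(t_1)y_j(t_1)-a_j(t_0)y_j(t_0)-\int_{t_0}^{t_1}a_j'y_j\,dt .
\]
This holds for all dyadic $I\subset(0,1)$, so $a_jy_j$ is $C^1$. Since $y$ is irregular, $a_j=0$.

Let $\mathcal M$ be the space of smooth $a\in\HH$ with $\langle\varphi(t),a\rangle=0$ for all $t\in(0,1)$. We have shown that it contains the $e_j$. For $a\in\mathcal M$, differentiating in time gives $\langle\varphi,\mathcal La\rangle=0$, that is,
\[
\sum_{j=1}^mz_j(t)\,\langle\varphi(t),B(e_j,a)\rangle=\langle\varphi(t),\nu\Delta a-B(v(t),a)\rangle .
\]
The right side and the coefficients of the $z_j$ are $C^1$. Since $z$ is irregular, $B(e_j,a)\in\mathcal M$ for each $j$. By Assumption~\ref{a:brackets}, $\mathcal M$ is dense. Thus $\varphi(t)=0$ for $0<t<1$, and $\varphi_1=0$ by continuity.
\end{proof}

\section{Hermite processes under shifts of the Gaussian noise}\label{app:Hermite}

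\begin{proof}[Proof of Proposition~\ref{prop:Hermite}]
The sequence $(\omega_n)$ is stationary and Gaussian, and its correlations tend to zero, so it is ergodic. The spectral density of $\xi_j$ is a multiple of $|s|^{\alpha-1}$. A step function $g$ supported in $[0,1]$ satisfies $|\widehat g(s)|\le C/(1+|s|)$, and therefore $\int|\widehat g(s)|^2|s|^{1-\alpha}ds<\infty$. So $g$ lies in the Cameron--Martin space of $\xi_j$, and the assertion on null sets follows from the Cameron--Martin theorem.

\emph{Construction and proof of \textup{(a)}.} Let $Z_N^{(k)}(t)$ be the integral in \eqref{eq:Wick}, and consider one component. The covariance $r_{N,N'}(s,s')=\E\,\xi_N(s)\xi_{N'}(s')$ is the average of the kernel \eqref{eq:cov} over a product of dyadic intervals containing $(s,s')$. It is bounded by $C|s-s'|^{-\alpha}$, and converges to $|s-s'|^{-\alpha}$ off the diagonal as $N,N'\to\infty$. Moreover,
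\[
\E\big[\He_k(\xi_N(s);\sigma_N^2)\He_k(\xi_{N'}(s');\sigma_{N'}^2)\big]=k!\,r_{N,N'}(s,s')^k .
\]
Since $k\alpha<1$, dominated convergence shows that $Z_N^{(k)}(t)$ is Cauchy in $L^2$. We also get
\[
\E|Z_N^{(k)}(t)-Z_N^{(k)}(s)|^2\le C|t-s|^{2-k\alpha}.
\]
All $L^p$ norms are equivalent on a fixed Wiener chaos, and $1-k\alpha/2>\frac12$. By Kolmogorov's criterion, $[Z_N^{(k)}]$ is bounded in every $L^p$, uniformly in $N$. Hence $[Z^{(k)}]$ has all moments, and $Z_N^{(k)}\to Z^{(k)}$ uniformly on $[0,1]$, in probability.

Fix a subsequence along which this convergence is almost sure for all $k\le q$. On $[0,1]$, the path $Z_N^{(k)}$ is a continuous function of $x=\omega_0$. Let $\Psi_k(x)$ be its uniform limit along the subsequence when the limit exists, and $0$ otherwise. By stationarity, $\Psi_k(\omega_n)$ is almost surely the increment path of $Z^{(k)}$ on $[n,n+1]$. For $h\in\DD$ and large $N$, replacing $x$ by $x+h$ replaces $\xi_N$ by $\xi_N+\dot h$. Formula \eqref{eq:shift} now follows from
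\[
\He_q(a+b;\sigma^2)=\sum_{k=0}^q\binom qk b^{q-k}\He_k(a;\sigma^2).
\]

\emph{Growth of variations.} Let $\Delta_I$ denote the increment over $I$. For a dyadic interval $J\subset[0,1]$ and $c\in\R^m$, set
\[
V_N^k(J,c)=\sum_{I\subset J}|c\cdot\Delta_IZ^{(k)}|,
\]
where $I$ runs over dyadic intervals of level $N$. By \eqref{eq:Wick} and the self-similarity of $\beta$, for large $N$ the variable $2^{-Nk\alpha/2}V_N^k(J,c)$ has the law of
\[
2^{-N}\sum_{0\le i<2^N|J|}|c\cdot\Psi_k(\omega_i)(1)| .
\]
The ergodic theorem therefore gives
\begin{equation}\label{eq:var}
2^{-Nk\alpha/2}\,V_N^k(J,c)\to|J|\,\E|c\cdot Z^{(k)}(1)|
\end{equation}
in probability. Along a subsequence, \eqref{eq:var} holds almost surely for all $k\le q$, all $J$ and all rational $c$. It then holds for all $c$, since both sides are seminorms in $c$. For $k\ge1$ and $c\ne0$ the limit is positive, because the covariance matrix of $Z^{(k)}(1)$ is a positive multiple of the identity. From now on we fix a realization with these properties, and take $N$ in this subsequence.

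\emph{Proof of \textup{(b)}.} Let $1\le k\le q$, and suppose that $c$ and $c\cdot Z^{(k)}$ are $C^1$ on $(0,1)$. Fix $t_0\in(0,1)$ and a dyadic interval $J\subset(0,1)$ containing it. With $t_I$ the left endpoint of $I$, the sum $\sum_{I\subset J}|c(t_I)\cdot\Delta_IZ^{(k)}|$ is bounded in $N$, because $c$ and $c\cdot Z^{(k)}$ have bounded variation on $J$ and $Z^{(k)}$ is bounded. Replace $c(t_I)$ by $c(t_0)$, multiply by $2^{-Nk\alpha/2}$, and apply \eqref{eq:var}. This gives
\[
\E|c(t_0)\cdot Z^{(k)}(1)|\le\sup_{t\in J}|c(t)-c(t_0)|\ \sum_{j=1}^m\E|Z_j^{(k)}(1)| ,
\]
where $c(t_0)$ is held fixed in the expectation. Shrinking $J$ shows that $c(t_0)=0$. Since $q\ge2$, this applies to both $k=q$ and $k=q-1$.

\emph{Proof of \textup{(c)}.} Formula \eqref{eq:shift} holds componentwise, so we may take $m=1$ and write $V_N^k(J)=V_N^k(J,1)$. Given $Y\in E$ and $\varepsilon>0$, we approximate $Z^{(q)}+Y$. Partition $[0,1]$ into dyadic intervals $J$ on which $Y$ oscillates by at most $\varepsilon$. For large $N$, define $h\in\DD$ by
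\[
\dot h=\frac{\Delta_JY}{q\,V_N^{q-1}(J)}\,\operatorname{sgn}\big(\Delta_IZ^{(q-1)}\big)\qquad\text{on each interval }I\subset J\text{ of level }N .
\]
By \eqref{eq:var}, $\|\dot h\|_\infty=O(2^{-N(q-1)\alpha/2})$, which tends to zero.

The term $k=q$ in \eqref{eq:shift} is $Z^{(q)}$. The term $k=q-1$ is $q\int_0^t\dot h\,dZ^{(q-1)}$. It agrees with $Y$ at the endpoints of each $J$, and is monotone along the points of level $N$ in $J$. Between consecutive such points it varies by at most $2q\|\dot h\|_\infty\|Z^{(q-1)}\|_\infty$. It is therefore uniformly within $\varepsilon+o(1)$ of $Y$. Each term with $k\le q-2$ is bounded, for large $N$, by
\[
C\|\dot h\|_\infty^2\Big(V_N^k([0,1])+2\|Z^{(k)}\|_\infty\Big)=O\big(2^{-N(q-1)\alpha}\,2^{N(q-2)\alpha/2}\big)=O(2^{-Nq\alpha/2}).
\]
Hence $\|\Psi_q(x+h)-Z^{(q)}-Y\|_\infty\le2\varepsilon$ for large $N$, which proves (c).
\end{proof}

\end{document}
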